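\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{parskip}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\Lo}{\mathrm{Lo}}
\newcommand{\Hi}{\mathrm{Hi}}
\newcommand{\mL}{\mathsf{L}}
\newcommand{\mM}{\mathsf{M}}
\newcommand{\mR}{\mathsf{R}}
\newcommand{\mE}{\mathsf{E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp lower-tail asymptotics for first-passage percolation\\ in every dimension}
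\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study first-passage percolation on $\Z^d$, $d\ge2$, with atomless weights of finite mean. In every direction and at every depth of lower large deviation, we prove that $\PP(T(0,x)\le t)\sim A(x,t)e^{-I(x,t)}$. Here $A$ is analytic and homogeneous of degree $-d/2$, and $I$ is analytic and strictly convex apart from its homogeneity. The conditioned geodesic converges to a Brownian bridge. The obstacle in high dimension is that $I$ might have a linear part next to the time constant, as its analogue does for directed polymers in weak disorder. We show that this happens in no dimension. A version of the slide of Fribergh and Hammond then gives an exact renewal structure with exponential tails.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This article concerns the event that two distant points of $\Z^d$ are joined by an unusually fast path in first-passage percolation. Theorem~\ref{t.main} gives its probability up to a factor that tends to one, and Theorem~\ref{t.bridge} gives the scaling limit of the geodesic on this event. Both hold in every dimension. Neither requires exact solvability or any assumption on the limit shape.

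\subsection{The first main result, on the probability of a fast passage}

Throughout, $d\ge2$, and $\nu$ is an atomless probability measure on $[0,\infty)$ with finite mean. We write $a$ for the infimum of its support. The edges of $\Z^d$ carry independent weights $\tau_e$ of law $\nu$.

Paths are nearest-neighbour and self-avoiding. A path $\pi$ has $|\pi|$ edges, whose weights sum to $T(\pi)$. The passage time $T(x,y)$ is the least value of $T(\pi)$ over paths from $x$ to $y$. It is almost surely attained by a unique path, the \emph{geodesic}. There is a norm $\mu$, the time constant, such that $T(0,\lfloor nx\rfloor)/n\to\mu(x)$ in $L^1$ for $x\in\R^d$; see~\cite{ADH}. We write $|x|$ for the $\ell^1$ norm.

\begin{definition}
The \emph{lower-tail region} is $\D=\{(x,t)\in\R^d\times\R: a|x|<t<\mu(x)\}$. The \emph{rate function} on $\D$ is
$$I(x,t)=-\lim_n n^{-1}\log\PP\big(T(0,\lfloor nx\rfloor)\le nt\big).$$
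\end{definition}
The limit exists and lies in $(0,\infty)$, and $I$ is convex and homogeneous of degree one. This is due to Kesten~\cite[Theorem 5.2]{Kesten} for axial $x$ and to Verges~\cite[Theorem 1.1]{Verges} in general.

\begin{theorem}\label{t.main}
\leavevmode
\begin{enumerate}
\item The function $I$ is real-analytic on $\D$. At each $y\in\D$, its Hessian is positive semi-definite with kernel $\R y$.
\item There is a real-analytic $A:\D\to(0,\infty)$, homogeneous of degree $-d/2$, such that
$$\PP\big(T(0,x)\le t\big)=(1+o(1))\,A(x,t)\,e^{-I(x,t)}$$
as $|x|\to\infty$ in $\Z^d$, uniformly for $(x,t)/|x|$ in compact subsets of $\D$.
\end{enumerate}
\end{theorem}

\subsection{The conditioned geodesic}

Let a particle follow the geodesic from $0$ to $x$, crossing each edge $e$ at constant speed in time $\tau_e$. For $u\in[0,1]$, let $\Gamma_x(u)$ be its position at time $uT(0,x)$.

\begin{theorem}\label{t.bridge}
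Let $x_j\in\Z^d$ and $t_j>0$ satisfy $|x_j|\to\infty$ and $(x_j,t_j)/|x_j|\to y\in\D$. Conditionally on $T(0,x_j)\le t_j$, the process
$$u\mapsto |x_j|^{-1/2}\big(\Gamma_{x_j}(u)-ux_j\big)$$
converges in law in $C([0,1],\R^d)$ to the Brownian bridge with covariance $(u\wedge u'-uu')\,(\nabla_x^2I(y))^{-1}$.
\end{theorem}

\subsection{The basics, and a strict inequality}

For $\lambda>0$, set
$$Z_\lambda(x)=\E e^{-\lambda T(0,x)},\qquad \xi_\lambda(x)=-\lim_n n^{-1}\log Z_\lambda(\lfloor nx\rfloor),$$
and $K_\lambda=\{h\in\R^d: h\cdot x\le\xi_\lambda(x)\text{ for all }x\}$. The following routine facts are proved in Section~\ref{s.tools}.

\begin{lemma}\label{l.basic}
\leavevmode
\begin{enumerate}
\item The function $\xi_\lambda$ is a norm and is concave in $\lambda$. We have $Z_\lambda\le e^{-\xi_\lambda}$ on $\Z^d$, and $\lambda a|x|<\xi_\lambda(x)\le\lambda\mu(x)$ for $x\ne0$.
\item The ratio $\xi_\lambda(x)/\lambda$ tends to $\mu(x)$ as $\lambda\downarrow0$ and to $a|x|$ as $\lambda\to\infty$.
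\item For $\delta>0$ there is $c>0$ such that $\PP(T(0,x)\le\mu(x)-\delta|x|)\le e^{-c|x|}$ for all $x\in\Z^d$.
\end{enumerate}
\end{lemma}

The bound $\xi_\lambda\le\lambda\mu$ is Jensen's inequality. The step that makes all dimensions accessible is that it is always strict.

\begin{theorem}\label{t.strict}
For all $d\ge2$, $\lambda>0$ and $x\neq0$, we have $\xi_\lambda(x)<\lambda\mu(x)$. Consequently $I(x,\mu(x)-s)=o(s)$ as $s\downarrow0$.
\end{theorem}

\subsection{Routes and renewal}

A \emph{route} $\gamma$ is a path from the origin together with a weight for each of its edges. Write $X(\gamma)$ for its endpoint and $Y(\gamma)=(X(\gamma),T(\gamma))\in\Z^d\times\R$. The concatenation $\gamma\circ\gamma'$ is formed by translating $\gamma'$ so that it starts at $X(\gamma)$. For measures on routes, $\circ$ denotes the image of the product measure under concatenation.

Let $\lambda>0$ and $h\in K_\lambda$, and put $\theta=(h,-\lambda)$. The \emph{gain} of a path $\pi$ from $z$ to $z'$ is $g(\pi)=h\cdot(z'-z)-\lambda T(\pi)$, so that $g=\theta\cdot Y$ on routes. The greatest gain of a path from $0$ to $x$ is $G(x)=h\cdot x-\lambda T(0,x)$. By Lemma~\ref{l.basic}(1),
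\begin{equation}\label{e.G}
\E e^{G(x)}\le1\qquad\text{for all }x\in\Z^d .
\end{equation}
Let $W$ be the measure on routes obtained by weighting the law of the geodesic from $0$ to $x$ by $e^{G(x)}$ and summing over $x\in\Z^d$.

\begin{theorem}\label{t.renewal}
Let $\lambda>0$ and $h\in\partial K_\lambda$. There are non-zero finite measures $\mL,\mM,\mR,\mE$ on routes with the following properties.
\begin{enumerate}
\item $W=\mE+\sum_{n\ge0}\mL\circ\mM^{\circ n}\circ\mR$.
\item For some $c>0$, the function $e^{c(|\gamma|+T(\gamma))}$ is integrable under all four measures.
\item Under $\mM$, we have $h\cdot X>0$ almost everywhere. Moreover, $e^{ik\cdot Y}$ is almost everywhere constant for no non-zero $k\in[-\pi,\pi]^d\times\R$.
\end{enumerate}
\end{theorem}

\subsection{Review of and comparison with prior work}

For first-passage percolation, the results of Kesten and Verges describe the lower tail at exponential scale; Verges also proves a large deviation principle for the whole random metric. We know of no earlier work on the smoothness or strict convexity of $I$, or on the prefactor.

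More is known for solvable planar last-passage models, where the corresponding event is the upper tail. Deuschel and Zeitouni~\cite{DZ} showed that the conditioned geodesic stays within $o(n)$ of the diagonal. For exponential weights, Basu and Ganguly~\cite{BG} found the log-probability to be $-nI-\log n+O(1)$ and the transversal exponent to be $1/2$. They expected this exponent to be universal, and asked about a Brownian bridge limit. Ganguly, Hegde and Zhang~\cite{GHZ} obtained that limit in the directed landscape and the continuum polymer; see also~\cite{BT} for conditional fluctuations in the exponential model. For general last-passage weights,~\cite{ABGS} gives large deviations of the geodesic's midpoint. Theorem~\ref{t.bridge} establishes the predicted behaviour in a model that is neither solvable, nor directed, nor planar. When $d=2$, our prefactor has the order found in~\cite{BG}.

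Dimension is a real issue. For a directed polymer with at least three transversal dimensions and high temperature, the normalized partition function is bounded in $L^2$~\cite{Bolthausen}. Its moment exponent is then linear on an interval, so the analogue of Theorem~\ref{t.strict} is false. Perturbing all the weights in a region, as Newman and Piza~\cite{NP} do, has a cost that is affordable only in the plane. Our proof changes weights on the geodesic alone. It uses zero temperature and polynomial volume growth.

The renewal argument starts from the \emph{slide} of Fribergh and Hammond~\cite{FH}. They cut a long finite percolation cluster at a given height, keep the upper part only up to translation, and replace the middle by a simple join that is a renewal point. For later work on finite connections, see~\cite{AK,FH2}. We slide the pieces of a geodesic in this way, each with a slab of its environment. A new difficulty is that being a geodesic depends on every edge of the lattice, so the pieces interact even across a join.

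Several further ideas are borrowed. The passage from renewal to sharp asymptotics, and the use of skeletons with the BK inequality, follow Ornstein--Zernike theory~\cite{CI,IV}. The counting in Section~\ref{s.gap} is in the spirit of Kesten's pattern theorem~\cite{Kesten63}. Section~\ref{s.exact} uses laces~\cite{BS}; Ott and Velenik~\cite{OV} earlier turned weak dependence into exact renewal by a different construction. Trading with a distant reservoir, as we do in Section~\ref{s.swap}, is familiar from canonical Gibbs measures~\cite{Georgii}. Junk and Lacoin~\cite{JL} use polynomial volume growth to exclude tree-like behaviour of polymers.

\subsection{Structure of the paper}

Section~\ref{s.asymp} derives Theorems~\ref{t.main} and~\ref{t.bridge} from Theorem~\ref{t.renewal}. Section~\ref{s.heur} outlines the remaining arguments and collects tools. The inequality in Theorem~\ref{t.strict} is proved in Section~\ref{s.swap}, and is used in Section~\ref{s.slide} to prove Theorem~\ref{t.renewal}. Positive constants $c$ and $C$ may depend on $d$, $\nu$ and $\theta$, and may change between appearances.

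\section{Asymptotic probability and geodesic shape via renewal}\label{s.asymp}

\subsection{Analyticity of the rate function}

The set $\K=\{(h,-\lambda):\lambda>0,\ h\in K_\lambda\}$ is convex, because $\xi_\lambda$ is concave in $\lambda$. For $y=(x,t)\in\D$, define
\begin{equation}\label{e.J}
J(y)=\sup_{\theta\in\K}\theta\cdot y=\sup_{\lambda>0}\big(\xi_\lambda(x)-\lambda t\big).
\end{equation}
We will prove Theorem~\ref{t.main} with $J$ in place of $I$. Its second part then shows that $I=J$.

Fix $y\in\D$. By Lemma~\ref{l.basic}(2), the supremum is positive and is attained at some $\theta=(h,-\lambda)$ with $\lambda\in(0,\infty)$ and $h\in\partial K_\lambda$. Apply Theorem~\ref{t.renewal} at this $\theta$. For $\theta'=(h',-\lambda')$ in a small ball $\mathcal U$ around $\theta$, set
$$F(\theta')=\int e^{(\theta'-\theta)\cdot Y}d\mM,$$
and define $\hat\mL,\hat\mR,\hat\mE$ from the other three measures in the same way. These functions are positive and analytic on $\mathcal U$.

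\begin{lemma}\label{l.level}
We have $\K\cap\mathcal U=\{F\le1\}$ and $F(\theta)=1$.
\end{lemma}
{\bf Proof.} Theorem~\ref{t.renewal}(1) gives
$$\sum_x e^{h'\cdot x}Z_{\lambda'}(x)=\hat\mE(\theta')+\hat\mL(\theta')\hat\mR(\theta')\sum_{n\ge0}F(\theta')^n .$$
The left side is finite if $h'$ is interior to $K_{\lambda'}$, and infinite if $h'\notin K_{\lambda'}$. So $F<1$ in the first case and $F\ge1$ in the second. By continuity, $F\le1$ on $\K\cap\mathcal U$.

Conversely, $F$ is strictly increasing in the direction $(h,0)$, because $h\cdot X>0$. Thus $F(\theta')\le1$ implies that $h'-sh\in K_{\lambda'}$ for small $s>0$, whence $h'\in K_{\lambda'}$. Finally, $F(\theta)<1$ would put $h$ in the interior of $K_\lambda$. \qed

Let $\mM_{\theta'}$ be the probability measure proportional to $e^{(\theta'-\theta)\cdot Y}d\mM$. Write $m$ and $\Sigma$ for the mean and covariance of $Y$ under it. By Theorem~\ref{t.renewal}(3), $m\ne0$ and $\Sigma$ is positive definite. Where $F=1$, we have $\nabla F=m$ and $\nabla^2F=\Sigma+mm^{\mathsf T}$.

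{\bf Proof of Theorem~\ref{t.main}(1).} Since $\theta$ maximizes $\theta\cdot y$ on $\{F\le1\}$, we have $y=N\nabla F(\theta)$ for some $N>0$. Consider the equations
\begin{equation}\label{e.system}
N\,\nabla F(\theta')=y',\qquad F(\theta')=1
\end{equation}
in the unknowns $(\theta',N)$. Their Jacobian is invertible, because $\nabla^2F$ is positive definite and $\nabla F\neq0$. They thus have an analytic solution $(\theta(y'),N(y'))$ for $y'$ near $y$. We extend it homogeneously, with degrees zero and one.

The point $\theta(y')$ maximizes $\theta'\cdot y'$ on $\K\cap\mathcal U$, and hence on the convex set $\K$. So $J(y')=\theta(y')\cdot y'$ is analytic, with $\nabla J=\theta(y')$. Differentiating~\eqref{e.system} gives
\begin{equation}\label{e.diff}
dy=N\,\nabla^2F\,d\theta+m\,dN,\qquad m\cdot d\theta=0 .
\end{equation}
Hence $d\theta\cdot dy=N\,d\theta\cdot\nabla^2F\,d\theta\ge0$, and $d\theta=0$ exactly when $dy$ is parallel to $y$. \qed

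We will need one more consequence of~\eqref{e.diff}. Let $\Pi_y(z,s)=z-(s/t)x$, so that $\Pi_ym=0$. The second equation says that $d\theta\cdot Y=dh\cdot\Pi_yY$. Applying $\Pi_y$ to the first, with $dy=(dx,0)$, we find
\begin{equation}\label{e.cov}
\big(\nabla_x^2J(y)\big)^{-1}=N\,\mathrm{Cov}(\Pi_yY).
\end{equation}

\subsection{Deriving the prefactor}

Let $Y_n=(X_n,T_n)$ be the random walk whose steps have the law of $Y$ under $\mM_{\theta'}$. Let $\phi$ be the centred Gaussian density of covariance $\Sigma$. By Theorem~\ref{t.renewal}(2,3), Stone's local limit theorem~\cite{Stone} applies. It states that, for each $r>0$,
$$n^{(d+1)/2}\,\PP\big(X_n=z,\ T_n\in[s-r,s]\big)-r\,\phi\big((w-nm)/\sqrt n\big)\to0$$
uniformly in $w=(z,s)\in\Z^d\times\R$. Its Fourier proof uses the second-order expansion of the characteristic function at the origin, and a bound below one on its modulus on compact sets that avoid the origin. Both are uniform for $\theta'$ near $\theta$, by joint continuity. Hence so is the convergence.

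Set $u_n(w)=\E\big[e^{-\lambda'(s-T_n)};\,X_n=z,\ T_n\le s\big]$. Splitting the range of $T_n$ into short intervals gives, with the same uniformity,
\begin{equation}\label{e.llt}
n^{(d+1)/2}u_n(w)-\phi\big((w-nm)/\sqrt n\big)/\lambda'\to0 .
\end{equation}
Suppose now that $F(\theta')=1$. For small $\zeta\in\R^{d+1}$, a change of measure gives $u_n(w)=e^{-\zeta\cdot w}F(\theta'+\zeta)^n\tilde u_n(w)$, where $\tilde u_n$ is defined at $\theta'+\zeta$. Since $F(\theta'+\zeta)\le e^{\zeta\cdot m+C|\zeta|^2}$, optimizing over $\zeta$ yields
\begin{equation}\label{e.tail}
u_n(w)\le Cn^{-(d+1)/2}\exp\big\{-c\min\big(|w-nm|^2/n,\,|w-nm|\big)\big\}.
\end{equation}
In particular, $\sum_nu_n(w)\le C(1+|w|)^{-d/2}$.

{\bf Proof of Theorem~\ref{t.main}(2).} It suffices to treat a sequence $y_j=(x_j,t_j)$ with $|x_j|\to\infty$ and $y_j/|x_j|\to y$. Take $\theta'=\theta(y_j)$ and $N=N(y_j)$, so that $y_j=Nm$ and $\theta'\to\theta$. By the definition of $W$,
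\begin{equation}\label{e.rep}
e^{J(y_j)}\,\PP\big(T(0,x_j)\le t_j\big)=\int{\bf 1}_{X=x_j,\,T\le t_j}\,e^{-\lambda'(t_j-T)}\,e^{(\theta'-\theta)\cdot Y}dW .
\end{equation}
Insert Theorem~\ref{t.renewal}(1). The measure $\mE$ contributes $O(e^{-c|x_j|})$. The rest is the integral of $\sum_nu_n(w)$, with $w=y_j-Y(\gamma)-Y(\gamma')$, over end routes $\gamma$ and $\gamma'$ drawn from the tilted versions of $\mL$ and $\mR$.

For fixed end routes, use~\eqref{e.llt} when $|n-N|\le K\sqrt N$ and~\eqref{e.tail} otherwise, and let $K\to\infty$. A Riemann sum gives
$$\sum_nu_n(w)\sim\frac{1}{\lambda'(2\pi N)^{d/2}\,(\det\Sigma)^{1/2}\,(m\cdot\Sigma^{-1}m)^{1/2}} .$$
End routes with $|Y|>|y_j|/4$ contribute an exponentially small amount. For the others, $\sum_nu_n(w)\le CN^{-d/2}$, and dominated convergence applies. We obtain the theorem, with $A$ equal to the last expression multiplied by $\hat\mL(\theta')\hat\mR(\theta')$. This function is analytic and homogeneous of degree $-d/2$ near the ray through $y$. The asymptotic determines $A$, so the local definitions agree. \qed

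Now that $I=J$, the second assertion of Theorem~\ref{t.strict} follows from the first. Indeed, $\Delta(\lambda)=\lambda\mu(x)-\xi_\lambda(x)$ is convex and positive, with $\Delta(0+)=0$. Given $\lambda_0>0$, formula~\eqref{e.J} gives $I(x,\mu(x)-s)\le\lambda_0s$ once $s<\Delta(\lambda_0)/\lambda_0$.

\subsection{Deriving the Brownian bridge}

{\bf Proof of Theorem~\ref{t.bridge}.} The conditional law of the geodesic is the measure on the right of~\eqref{e.rep}, normalized. By the preceding proof, for large $K$, all but a small fraction of its mass comes from terms where $|n-N|\le K\sqrt N$ and both end routes satisfy $|\gamma|+T(\gamma)\le K$. Fix such a term. Its $n$ middle routes are independent samples of $\mM_{\theta'}$, reweighted by the integrand in $u_n(w)$. Here $|w-nm|=O(\sqrt n)$, so $u_n(w)\ge cn^{-(d+1)/2}$, and $Y_n-w$ is tight.

For $k=\lfloor(1-\delta)n\rfloor$, the first $k$ steps have density $u_{n-k}(w-Y_k)/u_n(w)$ relative to the free walk. By~\eqref{e.llt}, this density is bounded and is uniformly approximated by the corresponding ratio of Gaussian densities. Donsker's theorem thus shows that $n^{-1/2}(Y_{\lfloor un\rfloor}-uw)$ converges on $[0,1-\delta]$ to a Brownian bridge of covariance $\Sigma$. Reversing the order of the steps preserves their law, which gives tightness near $u=1$. So the convergence holds on $[0,1]$.

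The reweighting increases probabilities by at most a power of $n$. By Theorem~\ref{t.renewal}(2), every middle route therefore has $|\gamma|+T(\gamma)\le C\log n$, with probability tending to one.

The particle completes the $k$th middle route at a fraction $u_k=T_k/t_j+O(1/n)$ of its journey, and $\max_k|u_k-k/n|\to0$ in probability. Since $\Pi_{y_j}w=O(1)$,
$$\Gamma_{x_j}(u_k)-u_kx_j=\Pi_{y_j}\big(Y_k-(k/n)w\big)+O(1).$$
The theorem follows from $n/|x_j|\to N(y)$ and~\eqref{e.cov}. \qed

\section{Heuristics and basic tools}\label{s.heur}

\subsection{First swap, then slide}

Suppose that $\xi_\lambda(v)=\lambda\mu(v)$. For a suitable $h$, a typical geodesic in direction $v$ then has zero average gain. By~\eqref{e.G} and polynomial volume growth, its gain over $m$ steps is of order at most $\log m$.

This is too rigid. Lowering weights on a geodesic leaves it a geodesic, but has a fixed cost in probability per unit of gain. We avoid this cost by \emph{exchanging} high weights in a window of the geodesic with low weights far along it. An exchange preserves the product measure. It also gives no advantage to any detour that bypasses both locations. We will see that a gain of $u$ in the window then costs only $e^{-\delta u}$, for $\delta$ as small as we wish. Taking $u$ to be a large multiple of $\log m$ is contradictory.

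Once $\xi_\lambda<\lambda\mu$ is known, paths in a typical environment lose gain at a linear rate, whereas a route under $W$ accumulates it. Such a route has many places at which its earlier and later parts lie in disjoint half-spaces. At any of them we may discard a bounded middle part, slide the upper part, and insert a straight run of very low weights. The freedom to choose these places shows that routes without such runs are exponentially rare. Shortcuts across a run are improbable, and an expansion absorbs them into the renewal structure.

\subsection{Tools}\label{s.tools}

Since $\nu$ has no atom at $a$, we may choose $c_0>0$ with $2d\,\E e^{-(\tau-a)/c_0}\le e^{-2}$. A union bound gives
\begin{equation}\label{e.slow}
\PP\big(\text{some path $\pi$ from $0$ has $|\pi|=n$ and }T(\pi)\le(a+c_0)n\big)\le e^{-n}.
\end{equation}

{\bf Proof of Lemma~\ref{l.basic}: (1).} The function $-\log Z_\lambda$ is subadditive, by the triangle inequality and Harris's inequality. Fekete's lemma gives the limit, which is a seminorm, and the bound $Z_\lambda\le e^{-\xi_\lambda}$. Concavity follows from H\"older's inequality and $\xi_\lambda\le\lambda\mu$ from Jensen's. By~\eqref{e.slow}, $Z_\lambda(x)\le e^{-\lambda a|x|}(e^{-\lambda c_0|x|}+e^{-|x|})$, which gives the strict lower bound.

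{\bf (2).} For $(x,t)\in\D$, splitting on the event $T\le nt$ gives $\xi_\lambda(x)\ge\min\{\lambda t,I(x,t)\}$. Since $I(x,t)>0$, the first limit follows. The second follows from (1) and $\xi_\lambda(x)\le-|x|\log\E e^{-\lambda\tau}$.

{\bf (3).} Norms that converge pointwise converge locally uniformly. Choose $\lambda$ with $\xi_\lambda(x)\ge\lambda(\mu(x)-\delta|x|/2)$ for all $x$, and apply Markov's inequality to $e^{-\lambda T(0,x)}$. \qed

We use two more standard results. The first is the greedy lattice animal bound~\cite{Martin}, \cite[Lemma~6.8]{DHS}. If the vertices of $\Z^d$ are marked independently, each with probability at most $p$, then
\begin{equation}\label{e.animal}
\E\max\big\{\text{number of marks on }\pi:\ \pi\text{ starts at }0,\ |\pi|\le n\big\}\le C_d\,n\,p^{1/d}\qquad(n\ge1).
\end{equation}
The second is the BK inequality for decreasing events of independent weights~\cite{BK,Kesten}. For finite families $\mathcal P_i$ of paths and non-increasing functions $f_i\ge0$, it gives
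\begin{equation}\label{e.bk}
\E\max_{\substack{\pi_i\in\mathcal P_i\\ \text{edge-disjoint}}}\ \prod_if_i(T(\pi_i))\le\prod_i\E\max_{\pi\in\mathcal P_i}f_i(T(\pi)).
\end{equation}
To see this, write $f_i=\int_0^\infty{\bf 1}_{f_i>s_i}\,ds_i$ and apply the inequality for each choice of the $s_i$.

\section{The strict inequality via swapping weights}\label{s.swap}

Here we prove that $\xi_\lambda<\lambda\mu$. Suppose instead that $\xi_\lambda(v)=\lambda\mu(v)$ for some $v\ne0$ and $\lambda>0$. Choose $h\in K_\lambda$ with $h\cdot v=\lambda\mu(v)$, and define the gain using $(h,-\lambda)$.

\subsection{The geodesic seen from a typical vertex}

Let $\gamma$ be the geodesic from $0$ to $\lfloor Nv\rfloor$, and let $n=|\gamma|$. Then $g(\gamma)/N\to0$ in $L^1$, and $n\ge cN$ for large $N$. By~\eqref{e.slow}, there is a constant $B$ with $\PP(n\le BN)\to1$.

Under $\PP_N$, we condition on $n\le BN$ and choose a root uniformly among the first $n$ vertices of $\gamma$. Label the vertices so that the root is $\gamma_0$. Edge $k$ joins $\gamma_{k-1}$ to $\gamma_k$ and has weight $\tau_k$. Any sequence of quantities attached to these indices is extended with period $n$, which makes it stationary under $\PP_N$. A fixed range of indices contains an end of $\gamma$ with probability $O(1/N)$, and we disregard this event when $N\to\infty$. Let $S_m$ be the total gain of edges $1,\dots,m$.

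\begin{lemma}\label{l.rigid}
There are constants $C$ and $C_1$ such that, for $b>a$, $m\ge2$ and $w\in\R$,
\begin{enumerate}
\item $\limsup_N\PP_N(\tau_0\le b)\le C\,\nu[a,b]^{1/d}$;
\item $\limsup_N\PP_N(S_m\ge w)\le Cm^{d+1}e^{-w/d}$;
\item $\limsup_N\PP_N(S_m\le-C_1\log m)\le1/10$.
\end{enumerate}
\end{lemma}
{\bf Proof: (1).} Apply~\eqref{e.animal} to the edges in each coordinate direction, and use $cN\le n\le BN$.

{\bf (2).} Mark $z$ if some path of $m$ edges from $z$ has gain at least $w$. By~\eqref{e.G}, this has probability at most $(2m+1)^de^{-w}$. The marks are independent within each residue class modulo $2m+1$. Apply~\eqref{e.animal} to each of the $(2m+1)^d$ classes.

{\bf (3).} Since $S_m\le|h|_\infty m$, part (2) gives $\limsup_N\E_N(S_m)_+\le C\log m$. Also $\E_NS_m=m\,\E_N[g(\gamma)/n]\to0$. So the negative part obeys the same bound, and Markov's inequality applies. \qed

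For vertices $\gamma_i,\gamma_j$ with $i<j$, let $D(i,j)$ be the infimum of the times of paths between them that use no edge of $\gamma$. The \emph{slack} of the interval $(i,j]$ is
$$s(i,j)=D(i,j)-(\tau_{i+1}+\dots+\tau_j).$$
Almost surely, a given path is the geodesic exactly when all its slacks are positive. In particular, it remains the geodesic if one of its weights is lowered.

Write $\omega^{k,w}$ for the configuration $\omega$ with $\tau_k$ replaced by $w$. Resampling one weight preserves $\PP$. Summing over the possible paths and roots, we find that, for any measurable $\Phi\ge0$ and Borel $E\subseteq[a,b]$,
\begin{equation}\label{e.lower}
\E_N\Big[{\bf 1}_{\tau_k>b}\int_E\Phi(\omega^{k,w})\,\nu(dw)\Big]\le\E_N\Phi .
\end{equation}

\subsection{Long detours from a given vertex have large slack}

Set $s_i^R=\min\{s(i,j):j>i+R\}$, where $\min\emptyset=\infty$.

\begin{lemma}\label{l.slack}
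For every $K>0$, we have $\lim_{R\to\infty}\limsup_N\PP_N(s_0^R\le K)=0$.
\end{lemma}
{\bf Proof.} Let $U_r$ and $V_r$ be the averages of $e^{-s_i^R}\in[0,1]$ over $-r\le i<0$ and over $0\le i<r$. By stationarity,
$$\E_N(U_r-V_r)^2=4\big(\E_NV_r^2-\E_NV_{2r}^2\big).$$
The sum over powers of two telescopes. So some $r\le R$ satisfies $\E_N|U_r-V_r|\le2(\log_2R)^{-1/2}$.

Fix $a<\alpha<b$. Suppose that $\tau_0>b$, and replace $\tau_0$ by a value in $[a,\alpha]$. For $-r\le i<0$, every interval in the definition of $s_i^R$ contains edge $0$. For $0\le i<r$, none does. The new averages therefore satisfy $U_r'\le e^{-(b-\alpha)}U_r$ and $V_r'=V_r$. Hence
$$\big(1-e^{-(b-\alpha)}\big)U_r\le|U_r-V_r|+|U_r'-V_r'| .$$
Integrate over the new weight and use~\eqref{e.lower} with $\Phi=|U_r-V_r|$. Since $\E_NU_r=\E_Ne^{-s_0^R}$, we obtain
$$\limsup_N\E_Ne^{-s_0^R}\le\limsup_N\PP_N(\tau_0\le b)+C(\alpha,b)\,(\log R)^{-1/2}.$$
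Let $R\to\infty$ and then $b\downarrow a$, using Lemma~\ref{l.rigid}(1). \qed

\subsection{Flexible edges}

Fix $b>a$ with $\limsup_N\PP_N(\tau_0\le b)\le1/100$. Choose $a<\alpha<\beta<b$ so that $\Lo=[a,\alpha]$ and $\Hi=[\beta,b]$ both have positive $\nu$-measure. Set
$$c_1=\tfrac1{100}\min\{\nu(\Lo),\nu(\Hi)\},\qquad \Delta=\lambda(\beta-\alpha),\qquad \delta=\min\{1,\Delta/(2d)\}.$$

\begin{definition}
Edge $k$ is \emph{$R$-flexible} if, when $\tau_k$ is set to $b$, all intervals of length at most $R$ that contain $k$ have positive slack. Given $R$, the \emph{candidates} are the edges whose index is a multiple of $R$. A candidate is \emph{low} if it is $R$-flexible with weight in $\Lo$, and \emph{high} if it is $R$-flexible with weight in $\Hi$.
\end{definition}
An edge with $\tau_k>b$ is $R$-flexible for every $R$. An interval of length at most $R$ contains at most one candidate. Thus the $R$-flexibility of a candidate does not depend on the weight of any candidate.

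Record for each edge whether its weight lies in $\Lo$, in $\Hi$ or in neither, and, for each $R$, whether it is $R$-flexible. These records form a stationary sequence in a compact space. Pass to a subsequence of $N$ along which their law converges, to $\Q$ say. The probability of any event that depends on finitely many of these discrete data then converges. Under $\Q$, call an edge \emph{$\infty$-flexible} if it is $R$-flexible for all $R$.

By the ergodic theorem, the following have limiting densities $\Q$-almost surely among the candidates $R,2R,\dots$: the low candidates, the high ones, and those that are $R$-flexible but not $\infty$-flexible. Call these random densities $\rho_\lo$, $\rho_\hi$ and $\rho_*$.

\begin{lemma}\label{l.density}
There is $R$ such that the event
$\Omega_0=\{\rho_\lo\ge c_1,\ \rho_\hi\ge c_1,\ \rho_*\le\delta c_1/4\}$
has $\Q(\Omega_0)\ge0.95$.
\end{lemma}
{\bf Proof.} Let $\lo$ be the number of low candidates among the first $m$, and let $V$ be the number of these $m$ candidates whose weight exceeds $b$. Apply~\eqref{e.lower} with $E=\Lo$, taking $\Phi$ to be the indicator that $k$ is low and $\lo=j+1$. Summing over the $m$ candidates $k$ gives
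$$\nu(\Lo)\,\E_N[V;\lo=j]\le(j+1)\,\PP_N(\lo=j+1)+o(1).$$
Sum over $j<c_1m$, and use $\limsup_N\E_N[m-V]\le m/100$. We find that
$$\Q(\lo<c_1m)\le\frac1{100}+\frac{c_1+1/m}{\nu(\Lo)}.$$
Hence $\Q(\rho_\lo<c_1)\le1/50$ for every $R$, and the same holds for $\rho_\hi$.

Flexibility is a decreasing property of $R$, so the mean of $\rho_*$ tends to zero as $R\to\infty$. For large $R$, Markov's inequality gives $\Q(\rho_*>\delta c_1/4)\le1/100$. \qed

\subsection{The swap}

Fix $R$ as in Lemma~\ref{l.density}. Let $K$ be a large constant and put $u=\lceil K\log m\rceil$. The \emph{main window} $J_0$ consists of the candidates $R,2R,\dots,mR$. For $1\le l\le u$, the \emph{reservoir} $J_l$ consists of the candidates in $(r_l,2r_l]$, where $r_l$ is chosen below. Write $\lo_l$ and $\hi_l$ for the numbers of low and high candidates in $J_l$. Let $\lo_l^\infty$ count the low ones that are $\infty$-flexible.

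Since $u=o(m)$, for all large $m$ we have
$$\frac{\hi_0-u}{\lo_0+u}\ge e^{-\delta/2}\,\frac{\rho_\hi}{\rho_\lo}$$
on $\Omega_0$, outside an event of $\Q$-probability $1/100$. Fix such an $m$, and choose $r_1,R_1,r_2,R_2,\dots,r_u,R_u$ in turn, as follows.
\begin{itemize}
\item Take $r_1\ge mR$ and $r_l\ge2r_{l-1}+R_{l-1}$, with $r_l$ so large that
$$\frac{\lo_l^\infty}{\hi_l+1}\ge e^{-\delta/2}\,\frac{\rho_\lo}{\rho_\hi}$$
on $\Omega_0$, outside an event of $\Q$-probability $1/(100u)$. This is possible because the limit inferior of the left side as $r_l\to\infty$ is at least $(1-\delta/4)\rho_\lo/\rho_\hi$, and $1-\delta/4>e^{-\delta/2}$.
\item Take $R_l\ge R$ so large that
$$\limsup_N\PP_N\big(s_i^{R_l}\le ub\text{ for some }0\le i\le2r_l\big)\le\frac1{100u}.$$
This is possible by Lemma~\ref{l.slack} and stationarity.
\end{itemize}
Let $\lo_l'$ count the low candidates in $J_l$ that are $R_l$-flexible, so that $\lo'_l\ge\lo_l^\infty$ under $\Q$. Let $\mathcal G$ be the event that no end of $\gamma$ has index in $[-R,2r_u+R_u]$, that $S_{mR}>-C_1\log(mR)$, and that, for each $1\le l\le u$,
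\begin{align}
&(\hi_0-u)\,\lo_l'\ge e^{-\delta}(\lo_0+u)(\hi_l+1),\label{e.ratio}\\
&s_i^{R_l}>ub\quad\text{for }0\le i\le2r_l .\label{e.loose}
\end{align}
Condition~\eqref{e.ratio} involves finitely many discrete data, and holds for all $l$ with $\Q$-probability at least $0.93$. With Lemma~\ref{l.rigid}(3), we see that $\PP_N(\mathcal G)\ge1/2$ for large $N$ in our subsequence.

A \emph{swap} selects distinct high candidates $k_1,\dots,k_u\in J_0$ and, for each $l\geq1$, a low and $R_l$-flexible candidate $k_l'\in J_l$. It exchanges the weights of $k_l$ and $k_l'$ for every $l$.

\begin{lemma}\label{l.swap}
On $\mathcal G$, the path $\gamma$ is still the geodesic after any swap, and $S_{mR}$ rises by at least $\Delta u$.
\end{lemma}
{\bf Proof.} The second claim is clear. For the first, we check that every interval $(i,j]$ keeps a positive slack. Only the weights of the edges $k_l'$ rise, so we may suppose that the interval contains one of them. Let $l$ be the least such index.

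If $i\le0$, the interval contains the whole main window. Every rise in it is then cancelled by an equal fall, and its slack does not decrease.

If $i>0$ and $j-i>R_l$, its slack exceeded $ub$ by~\eqref{e.loose}, since $i<2r_l$. The total rise is at most $ub$.

If $i>0$ and $j-i\le R_l$, then $j<2r_l+R_l$, so $k_l'$ is the only raised edge in the interval. Its new weight is at most $b$, and it was $R_l$-flexible. \qed

{\bf Proof of Theorem~\ref{t.strict}.} A configuration in $\mathcal G$ admits at least $(\hi_0-u)^u\prod_{l\ge1}\lo_l'$ swaps. After any of them, there are $\lo_0+u$ low candidates in $J_0$ and $\hi_l+1$ high candidates in $J_l$. The outcome therefore arises from at most
$$\mathcal N=(\lo_0+u)^u\prod_{l\ge1}(\hi_l+1)$$
swaps, and $\mathcal N$ is determined by the outcome.

Send mass $1/\mathcal N$ along every swap from every configuration in $\mathcal G$. By~\eqref{e.ratio}, each such configuration sends at least $e^{-\delta u}$. Each outcome receives at most one. For a given path, root and list of edges, the exchange of weights preserves $\PP$, and by Lemma~\ref{l.swap} it leaves the geodesic unchanged. So the expected masses sent and received under $\PP_N$ are equal. We conclude that
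$$\PP_N\big(S_{mR}\ge\Delta u-C_1\log(mR)\big)\ge e^{-\delta u}\,\PP_N(\mathcal G)\ge e^{-\delta u}/2 .$$
Compare this with Lemma~\ref{l.rigid}(2). Since $\delta\le\Delta/(2d)$, we get
$$e^{\Delta u/(2d)}\le C\,(mR)^{d+1+C_1/d}.$$
The numbers $\Delta$, $R$, $C$ and $C_1$ do not depend on $K$ or $m$. The bound is false if $K\Delta/(2d)>d+1+C_1/d$ and $m$ is large. This contradiction proves that $\xi_\lambda(v)<\lambda\mu(v)$. \qed

\section{Renewal via the slide}\label{s.slide}

Here we prove Theorem~\ref{t.renewal}. Fix $\lambda>0$ and $h\in\partial K_\lambda$. By lattice symmetry, we may suppose that $h_1=|h|_\infty$. Theorem~\ref{t.strict} provides $\delta_1>0$ with
\begin{equation}\label{e.margin}
h\cdot z\le\lambda\mu(z)-\delta_1|z|\qquad\text{for all }z\in\R^d.
\end{equation}
In particular, $h_1<\lambda\E\tau$. Since $h\cdot x=\xi_\lambda(x)$ for some $x\ne0$, Lemma~\ref{l.basic}(1) gives $h_1>\lambda a$. Set $\sigma=(h_1-\lambda a)/4$.

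The \emph{height} of $z\in\R^d$ is $h\cdot z$. For a path $\pi$, let $H(\pi)$ be the greatest difference in height between two of its vertices. Note that $H(\pi)\le h_1|\pi|$.

\subsection{Cuts, slabs and the cost of sliding}

\begin{lemma}\label{l.bulk}
There is $\e\in(0,2\sigma]$ such that, for $m\ge1$,
$$\PP\big(\text{some path $\pi$ from $0$ has $|\pi|=m$ and }\lambda T(\pi)\le H(\pi)+2\e m\big)\le Ce^{-2\e m}.$$
\end{lemma}
{\bf Proof.} By~\eqref{e.slow}, we may suppose that $T(\pi)\ge c_0m$. If $4\e\le\lambda c_0$, then $H(\pi)\ge\lambda c_0m/2$. So a lowest vertex $z$ and a highest vertex $z'$ of $\pi$ satisfy $|z'-z|\ge cm$. For small $\e$, \eqref{e.margin} then gives
$$\lambda T(z,z')\le h\cdot(z'-z)+2\e m\le\lambda\mu(z'-z)-\delta_1|z'-z|/2 .$$
Lemma~\ref{l.basic}(3) and a union bound over $z,z'$ show that this has probability at most $Ce^{-cm}$, with $c$ independent of $\e$. Decrease $\e$ so that $2\e\le c$. \qed

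Fix this $\e$. Call $\pi$ a \emph{fast path near $z$} if $\lambda T(\pi)<H(\pi)$ and $\pi$ starts within distance $H(\pi)/\e$ of $z$. Summing Lemma~\ref{l.bulk} over lengths and starting points,
\begin{equation}\label{e.fast}
\PP\big(\text{there is a fast path near $z$ with at least $m$ edges}\big)\le Ce^{-\e m}.
\end{equation}

\begin{definition}
For a route $\gamma$ of $n$ edges, now set $S_i=g(\gamma[0,i])-\e i$. An index $k$ is a \emph{cut} if $S_i\le S_k\le S_j$ whenever $0\le i\le k\le j\le n$.
\end{definition}
If $k$ is a cut and $i\le k\le j$, then
\begin{equation}\label{e.cut}
\lambda T(\gamma[i,j])+\e(j-i)\le h\cdot(\gamma_j-\gamma_i).
\end{equation}
So all earlier vertices are strictly lower than $\gamma_k$, and all later ones are strictly higher.

We consider four \emph{kinds} of route, according to whether the index $0$ is required to be a cut and whether $n$ is. A route of the kind with both requirements is a \emph{bridge}. The \emph{slab} of a route is the set of edges whose midpoints have height at least $0$ if the first requirement is made, and height less than $h\cdot X(\gamma)$ if the second is. With neither requirement, the slab is the whole lattice.

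A \emph{shortcut} for $\gamma$ is a path in its slab that joins two vertices $\gamma_i$ and $\gamma_j$, uses no edge of $\gamma$, and takes less time than $\gamma[i,j]$. A route is shortest in its slab exactly when it has no shortcut. Let $q(\gamma)$ be the probability of this, when the other edges have independent weights of law $\nu$. For each kind, define
$$W(d\gamma)=e^{g(\gamma)}q(\gamma)\,d\gamma,$$
where $d\gamma$ is counting measure on paths times product measure on their weights. For the kind with no requirement, this is the measure in Theorem~\ref{t.renewal}.

Given the kind and the endpoint, there is almost surely at most one shortest path in the slab. By~\eqref{e.G}, therefore,
\begin{equation}\label{e.poly}
W(|\gamma|=n)\le(2n+1)^d .
\end{equation}

A \emph{chain} is a list $P_0,\dots,P_k$ of non-trivial routes in which each end where two of them meet is required to be a cut. The \emph{slide} translates each route, together with its slab, so that it starts where the previous one ends. By~\eqref{e.cut}, the result $\gamma=P_0\circ\dots\circ P_k$ is a route. Its cuts are those of the $P_r$, and its slab is the disjoint union of theirs. Let $z_r$ be the vertex at \emph{junction} $r$, between $P_r$ and $P_{r+1}$.

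A shortcut $\pi$ from $\gamma_i$ to $\gamma_j$ has \emph{span} $[r,s]$ if $r$ and $s$ index the first and last slabs that contain an edge of $\pi$ or of $\gamma[i,j]$. The shortcuts of span $[r,r]$ are those for $P_r$ alone. For $r<s$, let $A_{r,s}$ be the event that there is a shortcut of span $[r,s]$. It is a decreasing event, and it depends only on $P_r,\dots,P_s$ and the weights in their slabs.

\begin{lemma}\label{l.short}
A shortcut $\pi$ of span $[r,s]$, with $r<s$, is a fast path near $z_r$. It satisfies $H(\pi)\ge h\cdot(z_{s-1}-z_r)$, and its endpoints lie within $H(\pi)/\e$ steps of $z_r$ along $\gamma$.
\end{lemma}
{\bf Proof.} Let $\pi$ join $\gamma_i$ to $\gamma_j$, with $i<j$. Either $\pi$ has an edge in the slab of $P_r$, or $\gamma_i$ precedes $z_r$. In both cases, $\pi$ has a vertex lower than $z_r$. Likewise it has a vertex at least as high as $z_{s-1}$. So the range of heights of $\pi$ contains $[h\cdot z_r,h\cdot z_{s-1}]$.

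Write $z_r=\gamma_k$, $i'=\min\{i,k\}$ and $j'=\max\{j,k\}$. The heights of $\gamma_{i'}$ and $\gamma_{j'}$ lie in this range. By~\eqref{e.cut},
$$\lambda T(\pi)+\e(j'-i')<\lambda T(\gamma[i',j'])+\e(j'-i')\le H(\pi).$$
The remaining claims follow. \qed

\begin{lemma}[The cost of sliding]\label{l.slide}
There is $c_*\in(0,1)$ such that every chain satisfies
$$q(P_0\circ\dots\circ P_k)\ge c_*^k\prod_rq(P_r).$$
\end{lemma}
{\bf Proof.} Let $c_*$ be the probability that there is no fast path near a given vertex $z$. To see that $c_*>0$, choose $m$ for which the bound in~\eqref{e.fast} is at most $1/2$. Since $h_1<\lambda\E\tau$, with positive probability every edge within distance $(h_1/\e+1)m$ of $z$ has $\lambda\tau_e>h_1$. This excludes fast paths of fewer than $m$ edges. Harris's inequality combines the two events.

Now sample independent weights on all edges; those on the edges of the route play no part in shortcuts. By Lemma~\ref{l.short}, the route has no shortcut if no $P_r$ has one and there is no fast path near any $z_r$. These events are increasing, so Harris's inequality applies again. \qed

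\subsection{Routes without renewals are exponentially rare}\label{s.gap}

A \emph{setback} of a route is an interval $[i,j]$ with $i<j$ and $S_j\le S_i$.

\begin{lemma}\label{l.setback}
There is an integer $M$ with the following property. For each kind, the routes of $n$ edges whose setbacks of length at least $M$ cover a length of at least $n/12$ have $W$-mass at most $Ce^{-cn}$.
\end{lemma}
{\bf Proof.} Among these setbacks, select non-overlapping ones of total length at least $n/24$. They divide the route into segments of lengths $m_0,\ell_1,m_1,\dots,\ell_r,m_r$, where the $\ell_i\ge M$ belong to the setbacks. Fix these lengths and the endpoints of the segments. At most one path with these data is shortest in its slab, so its expected contribution may be bounded by~\eqref{e.bk}.

By~\eqref{e.G}, a segment of length $m_i$ contributes a factor of at most one. On a setback of length $\ell$, we have $e^g=\min\{e^g,e^{\e\ell}\}$, which is a non-increasing function of the passage time. By Lemma~\ref{l.bulk}, the mean of its maximum over paths of $\ell$ edges is at most $e^{-2\e\ell}+Ce^{\e\ell}e^{-2\e\ell}\le Ce^{-\e\ell}$. Summing over endpoints gives
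$$\prod_i(2m_i+1)^d\prod_iC(2\ell_i+1)^de^{-\e\ell_i}.$$
Multiply by $\exp\{\frac\e2(\sum\ell_i-n/24)+\frac\e{96}(n-\sum m_i)\}\ge1$, and sum over the lengths. The result is at most $e^{-\e n/96}\sum_{r\geq1}U^{r+1}V^r$, where
$$U=\sum_{m\ge0}(2m+1)^de^{-\e m/96},\qquad V=\sum_{\ell\ge M}C(2\ell+1)^de^{-\e\ell/2}.$$
Choose $M$ so that $UV\le1/2$. \qed

Let $L\ge3Mh_1/\sigma$ be an integer, and let $0<\kappa\le\sigma/\lambda$. Both will be fixed in Lemma~\ref{l.link}. Split $[a,a+\kappa]$ into two disjoint intervals $E_1$ and $E_2$ of positive $\nu$-measure. A step in direction $e_1$ with weight in $[a,a+\kappa]$ raises $S$ by at least $\sigma$.

\begin{definition}
A \emph{join} is a run of $2L$ steps in direction $e_1$, of which the first $L$ have weights in $E_1$ and the last $L$ have weights in $E_2$. A \emph{renewal} of a route is a cut that is the midpoint of a join in the route.
\end{definition}
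Two distinct joins in a route cannot share an edge. We also record the following fact.
\begin{equation}\label{e.positive}
\text{If $|\gamma|=|X(\gamma)|$ and all weights of $\gamma$ are at most $a+\kappa$, then $q(\gamma)>0$.}
\end{equation}
Indeed, a shortcut from $\gamma_i$ to $\gamma_j$ has at least $j-i$ edges, so one of its first $j-i$ edges has weight below $a+\kappa$. As $a+\kappa<\E\tau$, with positive probability no nearby edge off $\gamma$ is of this type. In particular, joins are bridges with total $W$-mass $w_J>0$.

\begin{lemma}\label{l.finite}
The bridges with no renewal have finite total $W$-mass.
\end{lemma}
{\bf Proof.} Let $w$ be the mass of those with at most $n_0$ edges. Take $k$ of them, follow each by a join, and slide all the pieces together. The renewals of the result are exactly the midpoints of the inserted joins, so the pieces can be recovered from it. By Lemma~\ref{l.slide} and~\eqref{e.poly},
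$$(c_*^2\,w\,w_J)^k\le\sum_{n\le k(n_0+2L)}(2n+1)^d .$$
Letting $k\to\infty$ gives $w\le(c_*^2w_J)^{-1}$, whatever the value of $n_0$. \qed

\begin{proposition}\label{p.gap}
For each kind, $W(|\gamma|=n,\ \gamma\text{ has no renewal})\le Ce^{-cn}$.
\end{proposition}
{\bf Proof.} By Lemma~\ref{l.setback}, we need only consider the set $\mathcal A$ of such routes whose setbacks of length at least $M$ cover a length of less than $n/12$.

\emph{Clear windows.} The \emph{windows} are the intervals $[p,p+M]$ with $p=M,4M,7M,\dots$ and $p+2M\le n$. A window is \emph{clear} if it meets no setback of length at least $M$. A component of the union of these setbacks has some length $\ell\ge M$, and meets at most $2\ell/M$ windows. So, for large $n$, each route in $\mathcal A$ has at least $N_0=\lfloor n/(6M)\rfloor-1$ clear windows.

For a clear window $[p,p+M]$, let $i$ maximize $S$ on $[0,p]$, and let $j$ minimize $S$ on $[p+M,n]$. Clearness forces
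\begin{equation}\label{e.window}
i>p-M,\qquad j<p+2M,\qquad S_i<S_j .
\end{equation}
In particular, $\gamma_j$ is higher than $\gamma_i$.

\emph{Cutting.} Choose $k$ clear windows, and remove the corresponding segments $\gamma[i,j]$. This writes
$$\gamma=B_0\circ D_1\circ B_1\circ\dots\circ D_k\circ B_k,\qquad |D_r|\le3M .$$
The routes $B_1,\dots,B_{k-1}$ are bridges. The last index of $B_0$ is a cut of $B_0$, and the first index of $B_k$ is a cut of $B_k$. At their outer ends, these two routes keep the requirements of $\gamma$. By~\eqref{e.window}, the slabs of the $B_r$ are disjoint. They lie in the slab of $\gamma$, so each $B_r$ is shortest in its slab if $\gamma$ is.

We claim that no $B_r$ with $1\le r<k$ has a renewal. Suppose that index $l$ were one. The join around it shows that $S_l$ exceeds the value of $S$ at the start of $B_r$, and falls short of the value at its end, by at least $L\sigma\ge3Mh_1$. Each step raises $S$ by at most $h_1$. Together with~\eqref{e.window}, this shows that $S\le S_l$ at all indices before $B_r$, and $S\ge S_l$ at all indices after it. So $l$ would be a renewal of $\gamma$.

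\emph{Counting.} Different choices of windows give different decompositions. Write $W(\mathcal A)$ as a sum, over lattice paths, of expectations in the random environment. For each decomposition, bound $e^{g(D_r)}$ by $e^{3Mh_1}$, and keep only the stated properties of the $B_r$. These concern disjoint slabs, so the expectation factorizes. Now sum over the pieces, using Lemma~\ref{l.finite} for the bridges and~\eqref{e.poly} for $B_0$ and $B_k$. We obtain
$$\binom{N_0}{k}\,W(\mathcal A)\le C\,n^{2d+2}\,C_2^k$$
for some constant $C_2\ge1$. Take $k=\lfloor N_0/(eC_2)\rfloor$ and use $\binom{N_0}k\ge(N_0/k)^k$. Then $W(\mathcal A)\le Cn^{2d+2}e^{-k}$, as required. \qed

\subsection{From weak dependence to exact renewal}\label{s.exact}

A \emph{bead} is a bridge with no renewal that begins with the second half of a join and ends with the first half of one. It rises in height by at least $Lh_1$. A \emph{left end} is a route with no renewal whose last index is required to be a cut and which ends with the first half of a join. A \emph{right end} is defined symmetrically.

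Cutting at renewals is a bijection between routes that have a renewal and chains made of a left end, some beads and a right end. Indeed, in such a chain, a join that is not centred at a junction lies within one piece. From now on, chains are of this form, or are consecutive parts of such chains.

\begin{lemma}\label{l.link}
Let $\rho=160^{-2}$. We may fix $L$, and then $\kappa$, so that $\PP(A_{r,s})\le\rho^{s-r}$ for every chain and all $r<s$.
\end{lemma}
{\bf Proof.} If $s-r\ge2$, Lemma~\ref{l.short} gives a fast path near $z_r$ with at least $(s-r-1)L\ge(s-r)L/2$ edges. So~\eqref{e.fast} suffices when $L$ is large.

Let $s=r+1$. Shortcuts with $H(\pi)>\e L$ have more than $\e L/h_1$ edges. By~\eqref{e.fast}, they contribute at most $\rho/2$ when $L$ is large. Any other shortcut has both endpoints in the join centred at $z_r$, by Lemma~\ref{l.short}. As in the proof of~\eqref{e.positive}, it then uses an edge of weight below $a+\kappa$ within distance $3L$ of $z_r$. This has probability at most $d(6L+1)^d\,\nu[a,a+\kappa]$, which is at most $\rho/2$ for small $\kappa$. \qed

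For a chain whose pieces have $q>0$, set
$$Q[r,s]=\frac{q(P_r\circ\dots\circ P_s)}{q(P_r)\cdots q(P_s)} .$$
In sums over partitions of $[r,s]$ into intervals $\mathcal I$, we write $\#$ for the number of parts minus one.

\begin{proposition}\label{p.factor}
There are numbers $b[r,s]$, depending only on $P_r,\dots,P_s$, such that $b[r,r]=1$, $0<b[r,s]\le(2/3)^{s-r}$ and
$$Q[r,s]=\sum_{\text{partitions}}2^{-\#}\prod_{\mathcal I}b[\mathcal I].$$
\end{proposition}
{\bf Proof.} Let $\bar\PP$ be the law of the weights off the chain, conditioned on the increasing event that no single piece has a shortcut. The slabs remain independent under $\bar\PP$. We have $Q[r,s]=\bar\E\,\chi[r,s]$, where
$$\chi[r,s]=\prod_{r\le r'<s'\le s}\big(1-{\bf 1}_{A_{r',s'}}\big).$$
Say that the \emph{link} $(r',s')$ covers the junctions $r',\dots,s'-1$. Expand the product as a sum over sets of links. Let $\psi[r,s]$ be the part of the sum in which every junction is covered, and put $f[r,s]=\bar\E\,\psi[r,s]$. Thus $f[r,r]=1$. Grouping the terms by their uncovered junctions, and using independence,
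\begin{equation}\label{e.signed}
Q[r,s]=\sum_{\text{partitions}}\prod_{\mathcal I}f[\mathcal I].
\end{equation}

Inclusion-exclusion gives $\psi[r,s]=\sum(-1)^{\#}\prod\chi[\mathcal I]$, so $|\psi[r,s]|\le2^{s-r}$. Moreover, $\psi[r,s]$ vanishes unless the links whose events occur cover every junction. This last event is decreasing. By Harris's inequality, its $\bar\PP$-probability is at most its $\PP$-probability.

A minimal cover is determined by its sets of left and right endpoints, so there are at most $4^{s-r}$ of them. List the links of one from left to right. By minimality, those in odd positions use disjoint slabs, and so do those in even positions. One of these two families covers at least half of the junctions. Lemma~\ref{l.link} now gives
$$|f[r,s]|\le(8\sqrt\rho)^{s-r}=20^{-(s-r)} .$$

Define $b[r,s]=\sum2^{-\#}\prod f[\mathcal I]$. Writing $1=\frac12+\frac12$ at each division in~\eqref{e.signed} yields the asserted identity. It remains to show, by induction on $s$, that $b[r,s]/b[r,s-1]\in[1/3,2/3]$. Separating the last part of the partition gives
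$$b[r,s]-\tfrac12b[r,s-1]=f[r,s]+\tfrac12\sum_{l=r}^{s-2}b[r,l]\,f[l+1,s].$$
By induction, $0<b[r,l]\le3^{s-1-l}\,b[r,s-1]$ for $r\le l<s$. So the right side has modulus at most
$$\Big(\tfrac1{20}+\tfrac12\sum_{j\ge1}\big(\tfrac3{20}\big)^j\Big)\,b[r,s-1]<\tfrac16\,b[r,s-1].$$
This completes the induction. \qed

{\bf Proof of Theorem~\ref{t.renewal}: (1).} Give a chain $P_r,\dots,P_s$ the measure $b[r,s]\prod_iW(dP_i)$, and identify it with its concatenation. We define the four measures as follows.
\begin{itemize}
\item $\mM$ is one half of this measure on chains of beads.
\item $\mL$ is one half of it on chains that have a left end but no right end.
\item $\mR$ is this measure on chains that have a right end but no left end.
\item $\mE$ is this measure on chains with both ends, plus $W$ on routes with no renewal.
\end{itemize}
Since gain is additive, Proposition~\ref{p.factor} is the required identity. The first three measures are non-zero by~\eqref{e.positive}, and $\mE$ charges the trivial route.

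{\bf (2).} By Harris's inequality and Lemma~\ref{l.link},
$$Q[r,s]\ge\Big(1-\sum_{j\ge1}\rho^j\Big)^{s-r}\ge0.99^{s-r}.$$
Slide together $k$ beads of bounded length, and argue as in Lemma~\ref{l.finite}. We find that the beads have total $W$-mass at most $1/0.99$.

By~\eqref{e.cut}, beads and ends satisfy $\lambda T(\gamma)\le h_1|\gamma|$. By Proposition~\ref{p.gap} and dominated convergence, we may thus choose $c>0$ so that the $W$-integral of $e^{c(|\gamma|+T(\gamma))}$ is finite over ends and at most $1.1$ over beads. Since $\frac23\cdot1.1<1$, the bound on $b$ proves the claim for all chains.

There remain the routes of $n$ edges with no renewal. Those with $\lambda T\le4h_1n$ are handled by Proposition~\ref{p.gap}, after decreasing $c$. On the others, $e^{c(n+T)+g}\le e^{-h_1n}$ when $c$ is small. At most $(2n+1)^d$ geodesics from the origin have $n$ edges, so their contribution is summable too.

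{\bf (3).} Beads rise in height, so $h\cdot X>0$. For the second claim, note that $\mM\ge W/2$ on single beads.

Consider the routes that make $j\ge L$ steps in direction $e_1$ with weights in $E_2$, then either no step or one step in a direction $e_i$ with weight in $E_2$, and then $j$ steps in direction $e_1$ with weights in $E_1$. They contain no join. For large $j$ they are bridges, and hence beads. By~\eqref{e.positive}, they have $q>0$.

Suppose that $e^{ik\cdot Y}$ is $\mM$-almost everywhere constant. On each of these lattice paths, the passage time has an atomless law, so the last coordinate of $k$ vanishes. Comparing the paths with and without the extra step gives $k_i\in2\pi\Z$ for $1\le i\le d$. Hence $k=0$. \qed

\end{document}
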